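# Semisimple quantum cohomology, Hodge classes and algebraic cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hertling, Manin and Teleman proved that a projective manifold $V$ with generically semisimple even quantum cohomology is of Hodge–Tate type. In the first section we replace the even part of this statement by an inequality valid for every $V$: *the number of one-dimensional factors of the generic even quantum cohomology is at most the dimension of the space of Hodge classes, with equality exactly in the semisimple case.* If $\dim V\le 4$, the same bound holds for the number of all local factors.

In the second section we pass from Hodge types to cycles: *in the semisimple case, algebraic cycles span a proportion of $H^*(V^m)$ that is bounded away from zero uniformly in $m$.* Moreover, $V$ is rationally connected, and all of its cohomology is algebraic if $\dim V\le 5$.

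## §0. Introduction

**0.1. Contents of the paper.** Let $V$ be a complex projective manifold. Theorem 1.3 of [HMT], which builds on [BaMa], says that generic semisimplicity of the even quantum cohomology forces $h^{p,q}(V)=0$ for $p\ne q$. It remains the basic obstruction to semisimplicity; see e.g. [BGLLRX]. We improve it in two directions.

First, we drop the hypothesis. At the generic point, the even quantum cohomology is a product of $r$ local algebras, of which $s$ are one-dimensional. Let $\rho$ be the dimension of the span of the rational Hodge classes of all degrees. Theorem 1.4 states that
$$s\le\rho,$$
*with equality if and only if the algebra is semisimple.* The case $s=\dim H^{ev}(V)$ is the even part of the theorem of [HMT]. Theorem 1.5 gives $r\le\rho$ for all $V$ of dimension at most four, and for a large class in each higher dimension.

The closest earlier work is that of Katzarkov, Kontsevich, Pantev and Yu [KKPY]. They decompose quantum cohomology at parameters that are Hodge classes. There the Hodge group acts by algebra automorphisms, and every factor contains a Hodge class ([KKPY], Proposition 5.28). Similarly, X. Hu [Hu] uses monodromy to prove non-semisimplicity along the ambient locus of complete intersections. Such results do not bound $r$ and $s$, since factors may split when the parameter leaves the fixed locus. We deal with this by letting the symmetries act on the quantum connection at a parameter which they do not fix.

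Second, we strengthen the conclusion. Theorem 2.4 states that *if the even quantum cohomology is generically semisimple, then there is $c>0$ such that, for every $m\ge1$, the classes of algebraic cycles span a subspace of $H^*(V^m,\mathbf C)$ of dimension at least $c\cdot\dim H^*(V^m,\mathbf C)$.* This property implies that $V$ is of Hodge–Tate type. The converse implication would follow from the Hodge conjecture, which we do not assume. We also show that such a $V$, if defined over $\overline{\mathbf Q}$, has algebraic normalized periods.

Dubrovin's conjecture [Du] predicts a full exceptional collection on $V$, and hence $c=1$. We obtain $c=1$ only for $\dim V\le5$. This and the other remaining question are stated in 2.6.

## §1. Simple factors and Hodge classes

**1.1. Notation.** Let $V$ be connected of dimension $n\ge1$. Put $H=H^{ev}(V,\mathbf C)$ and $N=\dim H$. Denote the Poincaré form by $(\ ,\ )$ and the identity by $e$. Choose a basis $\Delta_a\in H^{2p_a}$ with dual coordinates $x_a$, and write $x=\sum x_a\Delta_a$ and $\partial_a=\partial/\partial x_a$.

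Let $\Lambda$ be the ring of formal sums $\sum a_\beta q^\beta$, $a_\beta\in\mathbf C$, over the effective curve classes modulo torsion. The ring $R=\Lambda[[x_a]]$ is a domain. Let $K$ be an algebraic closure of its fraction field; the $\partial_a$ extend to $K$. The quantum product is given by
$$(\gamma_1\circ\gamma_2,\gamma_3)=\sum_{\beta,k}\frac{q^\beta}{k!}\,\langle\gamma_1,\gamma_2,\gamma_3,\underbrace{x,\dots,x}_{k}\rangle_\beta .$$
Each genus zero correlator is the pairing with an algebraic cycle on a power of $V$, the image of a virtual fundamental class [Be].

Decompose the *generic algebra* into local factors:
$$A=(H\otimes K,\circ)=A_1\times\dots\times A_r .$$
Let $e_i$ be the identity of $A_i$, and let $\chi_i:A\to K$ be the corresponding character. Call $A_i$ *simple* if $\dim_KA_i=1$, and let $s$ be the number of simple factors. Generic semisimplicity means that $s=N$.

Write $C_\gamma=\gamma\circ$ and $C_a=C_{\Delta_a}$. Let $\mu$ act on $H^{2p}$ as $p-n/2$. Put $U=C_E$, where $E=c_1(V)+\sum(1-p_a)x_a\Delta_a$. The operators $C_\gamma$ are self-adjoint and $\mu$ is skew. The Frobenius manifold identities (see [Ma]) give
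$$[C_a,C_b]=0,\qquad \partial_aC_b=\partial_bC_a,\qquad \partial_aU=C_a+[C_a,\mu].\tag{1.1}$$
Put $M=A((z))$ and $w=z^{-1}$. By (1.1), the operators
$$\nabla_a=\partial_a+wC_a,\qquad \nabla_w=\partial_w+U-w^{-1}\mu$$
on $M$ commute. The form $\Phi(f,f')=(f(-z),f'(z))$ is nondegenerate and satisfies
$$\partial_a\Phi(f,f')=\Phi(\nabla_af,f')+\Phi(f,\nabla_af').$$

Let $\mathfrak g\subset\operatorname{End}_{\mathbf C}H$ be the Lie algebra of operators that annihilate the Poincaré form and all correlators $\langle\dots\rangle_\beta$, viewed as multilinear forms on $H$.

Let $\mathfrak h\subset\operatorname{End}_{\mathbf C}H$ be the complexified Lie algebra of the Hodge group of $H^{ev}(V,\mathbf Q)$. This group is connected and reductive, and it preserves degrees. Its invariants in $H^{\otimes k}$ are spanned by the Hodge classes ([De], §3). Since the correlators are algebraic, $\mathfrak h\subset\mathfrak g$. We have an orthogonal graded decomposition
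$$H=H^{\mathfrak h}\oplus W,\qquad \rho=\dim H^{\mathfrak h},$$
where $W$ is the sum of the nontrivial isotypic components. The projector $\pi$ onto $H^{\mathfrak h}$ lies in the unital associative algebra generated by $\mathfrak h$.

The following splitting lemma is standard; compare [HYZZ]. We prove the form that we need.

**1.2. Lemma.** *There is a decomposition $M=M_1\oplus\dots\oplus M_r$ over $K((z))$ whose projectors $P_i$ are power series in $z$ with constant terms $C_{e_i}$, such that:*

*(a) each $M_i$ is preserved by the $\nabla_a$, by $\nabla_w$, and by every $K((z))$-linear operator commuting with all $\nabla_a$;*

*(b) $\Phi(M_i,M_j)=0$ for $i\ne j$.*

*Moreover, the elements $u_i=\chi_i(E)$ of $K$ are pairwise distinct.*

**Proof.** Choose $\gamma\in H$ such that the $\chi_i(\gamma)$ are distinct. Put $C=C_\gamma$, and let $\partial$ be the derivative along $\gamma$. In a basis adapted to $A=\prod A_i$, the map $X\mapsto[C,X]$ is bijective on matrices with zero diagonal blocks.

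In this basis $z\nabla_\gamma=z\partial+C+O(z)$. Conjugation by $1+z^kX$ adds $[C,X]$ to the coefficient of $z^k$ in the matrix part and does not change the lower coefficients. Doing this for $k=1,2,\dots$, we obtain a basis of $A[[z]]$ in which
$$z\nabla_\gamma=z\partial+C(z),$$
with $C(z)$ block diagonal and $C(0)=C$. Its blocks define the $M_i$.

In the new basis, each operator in (a) has the form $\delta+B$. Here $\delta$ is $\partial_a$, $\partial_w$ or $0$, acting on coordinates, and $B$ is a matrix over $K((z))$. Let $B'$ be the off-diagonal part of $B$. Commutation with $\nabla_\gamma$ gives
$$z\,\partial B'+[C(z),B']=0.$$
If $B'\neq0$, its lowest coefficient commutes with $C$, which is impossible. This proves (a).

The $\Phi$-adjoint $P_i^*$ of $P_i$ commutes with all $\nabla_a$, hence with $P_j$ by (a). For $i\ne j$, the idempotent $P_i^*P_j$ vanishes modulo $z$, so it is zero. This proves (b).

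Finally, put $\Pi=C_{e_i}$ and differentiate the identity $\operatorname{tr}(\Pi U)=u_i\dim A_i$. The operator $\partial_a\Pi$ exchanges the image and the kernel of $\Pi$, while $U$ preserves both. Hence $\operatorname{tr}(\partial_a\Pi\cdot U)=0$. Also $\operatorname{tr}(\Pi[C_a,\mu])=0$, because $\Pi$ commutes with $C_a$. Thus (1.1) gives $\partial_au_i=\chi_i(\Delta_a)$, and the $u_i$ are distinct. ∎

Since $\mathfrak g$ moves the point $x$, its constant action on $A$ need not preserve the factors. We correct it by the usual term relating the Lie derivative to the covariant derivative:
$$\widehat\xi=\xi+w\,C_{\xi x},\qquad \xi\in\mathfrak g.$$

**1.3. Proposition.** *The map $\xi\mapsto\widehat\xi$ is a representation of $\mathfrak g$ on $M$ that preserves each $M_i$. There is a decomposition of complex $\mathfrak g$-modules*
$$H=H_1\oplus\dots\oplus H_r\qquad\text{with}\qquad M_i\cong H_i\otimes K((z)).$$
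*In particular $\dim H_i=\dim A_i$. If $A_i$ is simple, then $\mathfrak g$ acts on $H_i$ by zero.*

**Proof.** Invariance of the correlators and of the Poincaré form gives, for $\gamma\in H$,
$$[\xi,C_\gamma]=C_{\xi\gamma}+\sum_b(\xi x)_b\,\partial_bC_\gamma .\tag{1.2}$$
For $\gamma=\Delta_a$, the right hand side equals $\partial_aC_{\xi x}$ by (1.1). Therefore
$$[\nabla_a,\widehat\xi\,]=w\bigl(\partial_aC_{\xi x}+[C_a,\xi]\bigr)=0,$$
and $\widehat\xi$ preserves $M_i$ by Lemma 1.2(a).

Let $S$ be the solution of $\partial_aS=-wC_aS$ with $S|_{x=0}=1$. Its entries lie in the domain $\Lambda[w][[x_a]]$, which contains $R[w]$. The matrix $S^{-1}\widehat\xi S$ is killed by all $\partial_a$ and equals $\xi$ at $x=0$. Hence
$$\widehat\xi=S\xi S^{-1},$$
so we have a representation.

The linear equations $\widehat\xi X=X\xi$, $\xi\in\mathfrak g$, have coefficients in the infinite field $\operatorname{Frac}R[w]\subset K((z))$. They have the invertible solution $S$ over an extension of this field, hence an invertible solution over the field itself. Thus $M\cong H\otimes K((z))$ as a $\mathfrak g$-module.

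An indecomposable finite-dimensional complex representation stays indecomposable over any larger field, because its endomorphism algebra is the sum of $\mathbf C$ and a nilpotent ideal. By the Krull–Schmidt theorem, we can therefore group the indecomposable summands of $H$ into modules $H_i$ as required.

Suppose that $A_i$ is simple, and let $f$ span $M_i$. Then $\widehat\xi f=\kappa f$ with $\kappa\in\mathbf C$. The operator $\widehat\xi$ is skew for $\Phi$, since $\xi$ is skew, $C_{\xi x}$ is self-adjoint, and $w$ changes sign in the first argument. So $2\kappa\,\Phi(f,f)=0$. By Lemma 1.2(b) we have $\Phi(f,f)\ne0$, whence $\kappa=0$. ∎

Put $\widehat\pi=S\pi S^{-1}$. It is a noncommutative polynomial in the operators $\widehat\xi$, $\xi\in\mathfrak h$. Hence it is polynomial in $w$, and its value at $w=0$ is $\pi$. It projects $M$ onto its $\mathfrak h$-invariants along the other isotypic components.

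**1.4. Theorem.** *For every projective manifold $V$:*

*(i) $s\le\rho$, and equality holds if and only if the even quantum cohomology is generically semisimple;*

*(ii) the nilradical of $A$ has dimension at least $\frac12(N-\rho)$.*

**Proof.** (i) By Proposition 1.3, the $s$ lines $H_i$ belonging to simple factors lie in $H^{\mathfrak h}$. So $s\le\rho$. If $s=N$, then $\rho=N$ as well.

Conversely, let $s=\rho$. Then the remaining $H_i$ have no invariants, so $\widehat\pi$ is the sum of the $P_i$ over the simple factors. Now $\widehat\pi$ is a polynomial in $z^{-1}$, while the $P_i$ are power series in $z$. Hence both sides are constant, and $\pi=C_\varepsilon$, where $\varepsilon$ is the sum of the identities of the simple factors. Applying this to the Hodge class $e$ gives $e=\varepsilon$. Thus every factor is simple.

(ii) At most $\rho$ of the $H_i$ have nonzero $\mathfrak h$-invariants. The others lie in $W$, and they have dimension at least two by Proposition 1.3. So $r\le\rho+\frac12(N-\rho)$. The nilradical has dimension $N-r$. ∎

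The next theorem removes the factor $\frac12$ under a hypothesis that is empty for $n\le4$.

**1.5. Theorem.** *Assume that $H^{2p}(V,\mathbf C)$ is spanned by Hodge classes whenever $2\le p<n/2$. Then $H_i^{\mathfrak h}\ne0$ for every $i$. Consequently $r\le\rho$.*

**Proof.** We describe the relevant part of $M$ by polynomial eigenvectors of $\nabla_w$, and show that these cannot span a whole $M_i$.

*Step 1.* Put $T=W\cap H^2$. A class $\omega\in T$ is orthogonal to all curve classes, so $C_\omega=\omega\,\cup$ by the divisor axiom. Consequently
$$[\nabla_a,C_\omega]=0,\qquad [\nabla_w,C_\omega]=-w^{-1}C_\omega .\tag{1.3}$$
Consider the graded subspace
$$W'=\{\gamma\in W:\ \omega\cup\gamma\in W\text{ for all }\omega\in T\}.$$
We claim that $W'\subset H^n$. For $n=1$ we have $W=0$, so let $n\ge2$. The hypothesis and Poincaré duality give $W\subset H^2+H^n+H^{2n-2}$, and $W\cap H^{2n-2}$ is dual to $T$.

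If $\gamma\in W'\cap H^{2n-2}$, then $(\omega,\gamma)=(\omega\cup\gamma,e)=0$ for all $\omega\in T$. So $\gamma=0$.

If $\gamma\in W'\cap H^2$ and $\ell$ is ample, then $(\omega\cup\gamma,\ell^{n-2})=0$ for all $\omega\in T$. Since $\ell^{n-2}\gamma$ lies in $W\cap H^{2n-2}$, it is zero. So $\gamma=0$ by the hard Lefschetz theorem. The claim follows.

*Step 2.* For $\xi\in\mathfrak h$, the matrix $[\nabla_w,\widehat\xi\,]$ has entries in $R[w^{\pm1}]$ and commutes with all $\nabla_a$. It is therefore determined by its value at $x=0$. That value is zero by (1.2), because $\xi c_1(V)=0$ and $[\xi,\mu]=0$. Hence $\widehat\pi$ commutes with $\nabla_w$.

Define a $K[w]$-module
$$\mathcal N=\{f\in A[w]:\ \widehat\pi f=0,\ \ \widehat\pi C_\omega f=0\text{ for all }\omega\in T\}.$$
For $f\in\mathcal N$, the value $f|_{w=0}$ lies in $W'\otimes K$. By Step 1,
$$\mu f|_{w=0}=0,\qquad (f|_{w=0},e)=0.\tag{1.4}$$
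The first equality shows that $\nabla_wf$ is again a polynomial in $w$, of no greater degree. By (1.3) it lies in $\mathcal N$.

So $\mathcal N$ is the sum of the generalized eigenspaces of the $K$-linear operator $\nabla_w$. Since $[\nabla_w,w]=1$, each of them is generated over $K[w]$ by true eigenvectors. Indeed, if $D=\nabla_w-u$ and $D^{k+1}f=0$, then $D^k$ kills $f-w^kD^kf/k!$, and one concludes by induction on $k$.

We have $\nabla_w-u=(U-u)-z\mu-z^2\partial_z$. The lowest $z$-coefficient of a nonzero element of $M_j$ lies in $A_j$, so this operator is injective on $M_j$ unless $u=u_j$. The $u_j$ are distinct. Hence every eigenvector lies in a single $M_j$ and has eigenvalue $u_j$.

*Step 3.* Suppose that $H_i^{\mathfrak h}=0$. Then $\widehat\pi M_i=0$. Also $C_\omega M_i\subset M_i$, by (1.3) and Lemma 1.2(a). So the elements of $M_i$ satisfy the linear equations defining $\mathcal N$. These have coefficients in $K[w]$, so $M_i$ lies in the $K((z))$-span of $\mathcal N$. By Step 2, $M_i$ has a basis $f_1,\dots,f_d\in\mathcal N$ with $\nabla_wf_k=u_if_k$.

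Since $U$ is self-adjoint and $\mu$ is skew, this equation gives $\partial_w\Phi(f_k,f_l)=0$. Thus the Gram matrix of the basis has entries in $K$. It is invertible by Lemma 1.2(b), and
$$P_ie=\sum_{k,l}c_{kl}\,\Phi(f_k,e)\,f_l\qquad\text{with }c_{kl}\in K.$$
The right hand side is a polynomial in $z^{-1}$, and its constant term is zero by (1.4). The left hand side is a power series in $z$ with constant term $e_i\ne0$. This is a contradiction. ∎

**1.6. An example.** Let $V\subset\mathbf P^{n+1}$ be a smooth hypersurface of even dimension $n\ge4$ and degree at least three. A very general one has $\rho=n+1<N$, by the Noether–Lefschetz theorem. The correlators are deformation invariant, so for every such $V$, whatever its degree,
$$s\le n,\qquad r\le n+1 .$$
For a cubic fourfold $N=27$, and [HMT] gives only $r\le26$. We get $s\le4$ and $r\le5$. The small quantum product already shows that $s\ge3$ and $r\ge4$; see the introduction of [KKPY].

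## §2. Semisimplicity and algebraic cycles

**2.1. Notation.** Let $Z^m\subset H^*(V^m,\mathbf C)$ be the span of the classes of algebraic cycles of all codimensions.

If the even quantum cohomology is generically semisimple, then $H^{odd}(V)=0$ by [HMT], Proposition 1.2. So $H^*(V^m,\mathbf C)=H^{\otimes m}$. Following Grothendieck, we then consider the algebraic group
$$G=\{g\in GL(H):\ g^{\otimes m}\gamma=\gamma\text{ for all }m\text{ and all }\gamma\in Z^m\}.$$
We make no use of the standard conjectures, and we do not assume that $G$ is reductive.

**2.2. Proposition.** *If the even quantum cohomology of $V$ is generically semisimple, then $G$ is finite.*

**Proof.** The group $G$ fixes the class of the diagonal, so it preserves the Poincaré form. It also fixes the cycles that define the correlators. Hence $\operatorname{Lie}G\subset\mathfrak g$. All factors are simple, so $\mathfrak g=0$ by Proposition 1.3. ∎

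To turn finiteness into a count of cycles, we use the following statement of linear algebra. The idea of treating cycles on all powers as covariants of a general linear group appears in the work of O'Sullivan; see e.g. [OS].

**2.3. Proposition.** *Let $H$ be a complex vector space of dimension $N$. For $m\ge1$, let $Z^m\subset H^{\otimes m}$ be subspaces stable under the symmetric groups $\mathfrak S_m$, with $Z^m\otimes Z^k\subset Z^{m+k}$. Assume that $Z^1\ne0$, that $Z^2$ contains a nondegenerate tensor $\delta$, and that the pointwise stabilizer of all $Z^m$ in $GL(H)$ is finite. Then there is $c>0$ such that $\dim Z^m\ge cN^m$ for all $m$.*

**Proof.** Below, $c_1,c_2,\dots$ are positive constants independent of $k$ and $m$. We use Schur–Weyl duality and the dimension formulas of [FH], Lectures 4 and 6.

*Step 1.* Put $F=\mathbf C^N$. Let $\mathcal B_k$ be the space of polynomials on $\operatorname{Hom}(H,F)$ spanned by the coordinates of the maps
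$$g\mapsto g^{\otimes k}\gamma,\qquad\gamma\in Z^k.$$
With $\mathcal B_0=\mathbf C$, the sum $\mathcal B=\bigoplus\mathcal B_k$ is a graded algebra.

By noetherianity, finitely many of the tensors $\gamma$ already have a finite common stabilizer. The corresponding polynomial map has finite fibres on the open set of invertible $g$. Hence $\mathcal B$ contains $N^2$ algebraically independent homogeneous elements. Passing to powers, we may take them of one degree $d$. Their monomials of degree $\lfloor k/d\rfloor$, multiplied by a suitable power of a nonzero element of $\mathcal B_1$, are linearly independent in $\mathcal B_k$. Thus
$$\dim\mathcal B_k\ge c_1k^{N^2-1}.$$

*Step 2.* Write $H^{\otimes k}=\bigoplus_\nu\mathbb S_\nu H\otimes[\nu]$. Here $\nu$ runs over the partitions of $k$ with at most $N$ parts, and $[\nu]$ is the irreducible $\mathfrak S_k$-module, of dimension $f_\nu$. Then $Z^k=\bigoplus Y_\nu\otimes[\nu]$ for some subspaces $Y_\nu\subset\mathbb S_\nu H$. Put $y_\nu=\dim Y_\nu$ and $d_\nu=\dim\mathbb S_\nu F$.

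The space $\mathcal B_k$ is the image of $Z^k\otimes(F^*)^{\otimes k}$ in the $\mathfrak S_k$-coinvariants of $H^{\otimes k}\otimes(F^*)^{\otimes k}$. So, as a $GL(F)$-module,
$$\mathcal B_k=\bigoplus_\nu Y_\nu\otimes\mathbb S_\nu F^* .$$
Step 1 now reads
$$\sum_{|\nu|=k}y_\nu d_\nu\ge c_1k^{N^2-1}.\tag{2.1}$$

The determinant of the matrix $g^{\otimes2}\delta$ belongs to $\mathcal B_{2N}$, and it is a nonzero multiple of $(\det g)^2$. Multiplication by it is injective and adds $2$ to each of the $N$ parts of a partition. Therefore
$$y_{\nu+(j,\dots,j)}\ge y_\nu\qquad\text{for even }j\ge0.\tag{2.2}$$

*Step 3.* Let $m$ be large. Choose $k\equiv m\pmod{2N}$ with $\sqrt m\le k<\sqrt m+2N$. Then $j=(m-k)/N$ is even and nonnegative. For $|\nu|=k$ put $\lambda=\nu+(j,\dots,j)$, a partition of $m$, and put $l_t=\lambda_t+N-t$ for $1\le t\le N$. The dimension formulas are
$$f_\lambda=\frac{m!}{\prod_tl_t!}\prod_{t<t'}(l_t-l_{t'}),\qquad d_\nu=d_\lambda=\prod_{t<t'}\frac{l_t-l_{t'}}{t'-t}.$$
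So $f_\lambda\ge d_\nu\,m!/\prod_tl_t!$.

The sum of the $l_t$ is $m'=m+N(N-1)/2$, and $|l_t-m'/N|\le k+N=O(\sqrt m)$. By Stirling's formula, uniformly in $\nu$,
$$\frac{m'!}{\prod_tl_t!}\ge c_2N^m m^{-(N-1)/2},\qquad \frac{m!}{m'!}\ge c_3m^{-N(N-1)/2}.$$
Hence $f_\lambda\ge c_2c_3\,d_\nu N^mm^{-(N^2-1)/2}$. Combining this with (2.2) and (2.1), we get
$$\dim Z^m\ \ge\ \sum_{|\nu|=k}y_\nu f_{\nu+(j,\dots,j)}\ \ge\ c_1c_2c_3\,N^m\Bigl(\frac{k}{\sqrt m}\Bigr)^{N^2-1}\ \ge\ c_1c_2c_3\,N^m .$$
For the finitely many remaining $m$ we have $Z^m\ne0$, so it suffices to decrease the constant. ∎

**2.4. Theorem.** *Let the even quantum cohomology of $V$ be generically semisimple. Then:*

*(i) there is $c>0$ such that, for all $m\ge1$,*
$$\dim Z^m\ \ge\ c\cdot\dim H^*(V^m,\mathbf C);$$

*(ii) $V$ is rationally connected;*

*(iii) $H^{2p}(V,\mathbf Q)$ is spanned by algebraic cycles for $p\le2$ and for $p\ge n-2$. In particular, (i) holds with $c=1$ if $n\le5$.*

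**Proof.** (i) Cycle classes are stable under permutations of the factors and under exterior products. The space $Z^1$ contains $e$, and $Z^2$ contains the class of the diagonal, which is nondegenerate. So Propositions 2.2 and 2.3 apply.

(ii) This is the familiar argument with point insertions, which goes back to Kollár and Ruan. Since $A$ is reduced, $[pt]\circ[pt]\ne0$. So some correlator $\langle[pt],[pt],\dots\rangle_\beta$ is nonzero. The first two evaluation maps must then send the corresponding space of stable maps onto $V\times V$. Thus any two points of $V$ lie on a connected union of rational curves. For a complex projective manifold this implies rational connectedness [KMM].

(iii) By Theorem 1.4, every class in $H^{2p}(V,\mathbf Q)$ is a Hodge class. For $p\le1$ it is algebraic by the Lefschetz theorem. Bloch and Srinivas proved the Hodge conjecture in degree four for manifolds whose group $CH_0$ is supported in dimension at most three ([BlSr], Theorem 1). By (ii) we have $CH_0(V)=\mathbf Z$, which settles $p=2$. The remaining cases follow by the hard Lefschetz theorem. ∎

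Property (i) alone implies the conclusion of [HMT], for any projective manifold. To see this, put $h(t)=\sum h^{p,q}(V)\,t^{p-q}$. Cycle classes have type $(p,p)$, so $\dim Z^m$ is at most the constant term of $h(t)^m$. If $h$ is not constant, then $|h(t)|<h(1)$ at almost every point of the unit circle. In that case the constant term is $o(h(1)^m)$, and (i) fails.

**2.5. Corollary.** *Let $V$ be defined over $\overline{\mathbf Q}$, with generically semisimple even quantum cohomology. Then*
$$(2\pi i)^{-p}\int_\sigma\eta\ \in\ \overline{\mathbf Q}\qquad\text{for all }\ \eta\in H^{2p}_{dR}(V/\overline{\mathbf Q}),\ \ \sigma\in H_{2p}(V,\mathbf Q).$$

**Proof.** Consider the linear isomorphisms from de Rham to Betti cohomology whose tensor powers match the two classes of every $\overline{\mathbf Q}$-cycle on every $V^m$. They form a variety over $\overline{\mathbf Q}$. The comparison isomorphism, divided by $(2\pi i)^p$ in degree $2p$, is one of its complex points.

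Every complex cycle on $V^m$ is homologous to one defined over $\overline{\mathbf Q}$. So any two complex points of this variety differ by an element of $G$. By Proposition 2.2 the variety is finite, and all its points are defined over $\overline{\mathbf Q}$. ∎

**2.6. Problems.** Two natural sharpenings are not proved here.

*(a) Does generic semisimplicity imply that all of $H^*(V)$ is algebraic when $\dim V\ge6$?*

*(b) Does $r\le\rho$ hold for every projective manifold?*

For (a), the cycles defined by Gromov–Witten theory do not suffice. They are invariant under monodromy, and so they do not separate the two rulings of an even-dimensional quadric of dimension at least four. For (b), it would be enough to show that every $H_i$ in Proposition 1.3 has a nonzero $\mathfrak h$-invariant vector. The first case not covered by Theorem 1.5 is that of fivefolds whose $H^4$ is not spanned by Hodge classes.

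## References

[BaMa] A. Bayer, Yu. Manin. *(Semi)simple exercises in quantum cohomology.* The Fano Conference, Univ. Torino, 2004, 143–173. arXiv:math/0103164.

[Be] K. Behrend. *Gromov–Witten invariants in algebraic geometry.* Invent. Math. 127 (1997), 601–617.

[BGLLRX] P. Belmans, S. Galkin, N. C. Leung, C. Li, M. Reineke, R. Xiong. *A-D-E diagrams, Hodge–Tate hyperplane sections and semisimple quantum cohomology.* arXiv:2509.01101.

[BlSr] S. Bloch, V. Srinivas. *Remarks on correspondences and algebraic cycles.* Amer. J. Math. 105 (1983), 1235–1253.

[De] P. Deligne. *Hodge cycles on abelian varieties.* Lecture Notes in Math. 900, Springer, 1982, 9–100.

[Du] B. Dubrovin. *Geometry and analytic theory of Frobenius manifolds.* Proc. ICM Berlin 1998, vol. 2, 315–326.

[FH] W. Fulton, J. Harris. *Representation theory. A first course.* Springer, 1991.

[HMT] C. Hertling, Yu. Manin, C. Teleman. *An update on semisimple quantum cohomology and F-manifolds.* Proc. Steklov Inst. Math. 264 (2009), 62–69. arXiv:0803.2769.

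[Hu] X. Hu. *Big quantum cohomology of Fano complete intersections.* arXiv:1501.03683.

[HYZZ] T. Hinault, T. Y. Yu, C. Zhang, S. Zhang. *Decomposition and framing of F-bundles and applications to quantum cohomology.* arXiv:2411.02266.

[KKPY] L. Katzarkov, M. Kontsevich, T. Pantev, T. Y. Yu. *Birational invariants from Hodge structures and quantum multiplication.* arXiv:2508.05105.

[KMM] J. Kollár, Y. Miyaoka, S. Mori. *Rationally connected varieties.* J. Algebraic Geom. 1 (1992), 429–448.

[Ma] Yu. Manin. *Frobenius manifolds, quantum cohomology, and moduli spaces.* AMS Colloquium Publications 47, 1999.

[OS] P. O'Sullivan. *A finiteness theorem for algebraic cycles.* arXiv:1003.4789.
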